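\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathbb O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\W}{\mathcal W}
\newcommand{\CC}{\mathcal C}
\newcommand{\vac}{\mathbf 1}
\newcommand{\te}{\tilde e}
\DeclareMathOperator{\ad}{ad}
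\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ini}{in}

\title{Principal Subspaces as Degenerations of Rational W-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every simply-laced Lie algebra $\fg$ and every positive integer $k$ the Feigin--Stoyanovsky principal subspace of $L_k(\fg)$ is a flat degeneration of a simple, lisse, rational vertex subalgebra of $L_k(\fg)$.
For $\fsl_{2n+1}$ this is a theorem of Stoyanovsky.
In all other types the rational algebra is an exceptional W-algebra at an admissible level with denominator two.
We deduce presentations, monomial bases and fermionic character formulae for these W-algebras, and we identify the Nahm sum of the principal subspace with one of their irreducible characters.
\end{abstract}

\maketitle
\tableofcontents

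\section{Introduction}

An identity of Rogers--Ramanujan type often says that two very different vertex algebras have the same character.
The sum side comes from the principal subspace $P_k(\fg)$ of Feigin and Stoyanovsky \cite{FS}, the vertex subalgebra of the simple affine vertex algebra $L_k(\fg)$ generated by a maximal nilpotent subalgebra $\fn\subset\fg$.
The modular side should come from a rational vertex operator algebra.
We find this rational algebra for every simply-laced $\fg$ and every $k\geq1$, and we place the two algebras in one flat family.

\begin{thm}[Main result, Theorem \ref{thm:main}]\label{thm:intro}
Let $\fg$ be as in Table \ref{tab}, let $k\geq 1$, and let $\W_k$ be the simple W-algebra of $(\fs,f)$ at level $\ell_k$.
There are an embedding of vertex algebras $\phi:\W_k\hookrightarrow L_k(\fg)$ and a coweight $\gamma$ of $\fg$ such that
\[
	\lim_{\epsilon\to0}\ \epsilon^{-\gamma}\,\phi(\W_k)=P_k(\fg)\,.
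\]
In particular, $P_k(\fg)$ is the special fiber of a flat family of vertex algebras over $\C[\epsilon]$ whose other fibers are $\W_k$.
\end{thm}

\begin{table}[h]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|c|c||c|c}
$\fg$ & $\fs$ & orbit of $f$ & $\ell_k$ & $\fa_0$ & $\fm$\\ \hline
$A_{2n-1}$ & $C_n$ & $(2,1^{2n-2})$ & $k-\frac12$ & $C_{n-1}$ & $nA_1$\\
$D_{2n}$ & $D_{2n}$ & $(3,2^{2n-2},1)$ & $k-2n+\frac32$ & $C_{n-1}$ & $D_{2n}$\\
$D_{2n+1}$ & $B_{2n}$ & $(2^{2n},1)$ & $k-2n+\frac32$ & $C_{n}$ & $D_{2n}$\\
$E_6$ & $F_4$ & $A_1$ & $k-\frac52$ & $C_3$ & $D_4$\\
$E_7$ & $E_7$ & $4A_1$ & $k-\frac{17}2$ & $C_3$ & $E_7$\\
$E_8$ & $E_8$ & $4A_1$ & $k-\frac{29}2$ & $C_4$ & $E_8$
\end{tabular}
\medskip
\caption{Here $n\geq2$. The last two columns are used in the proofs.}\label{tab}
\end{table}

In this theorem, $\fs\subset\fg$ is the fixed subalgebra of the diagram automorphism $-w_0$, and the level is given uniformly by
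\begin{equation}\label{eq:level}
	\ell_k+h^\vee_{\fs}=k+\tfrac{h+1}{2}\,,
\end{equation}
where $h$ is the Coxeter number of $\fg$.
The algebras $\W_k$ are exceptional W-algebras, so they are lisse \cite{Ara} and rational \cite{AvE,McR}.
To describe the limit, attach signs $\varepsilon_i=\pm1$ to the nodes of the Dynkin diagram so that adjacent nodes have opposite signs, with $-1$ at the trivalent node in types $D$, $E$ and $+1$ at the two ends in type $A$.
Let $\zeta$ be the coweight with $\alpha_i(\zeta)=\varepsilon_i$.
The limit is taken in the Grassmannians of the eigenspaces of $L_0+\zeta_0$, which are finite-dimensional.

The simply-laced types missing from the table are $A_{2n}$ and $A_1$.
The first is the theorem of Stoyanovsky \cite{Sto}, who degenerated $L_k(\fsp_{2n})$ to $P_k(\fsl_{2n+1})$.
The second leads to the Virasoro minimal models $(2,2k+3)$, see Remark \ref{rmk:A1}.
Thus every simply-laced principal subspace is a degeneration of a rational vertex operator algebra.

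The degeneration carries information in both directions.
Let $C_{ij}$ be the Cartan matrix of $\fg$, let $r$ be its rank, and put $(q)_m=\prod_{j=1}^m(1-q^j)$.
By \cite{FS,Geo,BK},
\begin{equation}\label{eq:nahm}
	\chi_k(z;q):=\tr_{P_k(\fg)}q^{L_0}z^{\zeta_0}
	=\sum_{m\in\Z_{\geq0}^{rk}}
	\frac{q^{\frac12\sum_{i,j=1}^r\sum_{s,t=1}^k C_{ij}\min(s,t)\,m_{is}m_{jt}}\ z^{\sum_{i,s}s\,\varepsilon_i\,m_{is}}}{\prod_{i,s}(q)_{m_{is}}}\,.
\end{equation}
We write $L_0^W$ for the conformal weight in $\W_k$.

\begin{thm}[Corollary \ref{cor:W} and Theorem \ref{thm:ramond}]
In the setting of Theorem \ref{thm:intro}:
\begin{enumerate}
\item The maximal ideal of the universal W-algebra is generated by the $(k+1)$st power of a single current of weight one.
\item The quasi-particle basis of $P_k(\fg)$ lifts to a basis of $\W_k$, and $\tr_{\W_k}q^{L_0^W+y_0}=\chi_k(q;q)$ for a Cartan current $y$ of $\W_k$.
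\item Up to a power of $q$, the Nahm sum $\chi_k(1;q)$ is the character of an irreducible Ramond twisted $\W_k$-module.
\end{enumerate}
\end{thm}

The closest earlier work after \cite{Sto} is that of Creutzig and Garner \cite{CG}.
They degenerate $L_k(\mathfrak{osp}_{1|2n})$ to a superspace whose homology is $P_k(\fsl_{2n})$, and so prove an identity conjectured by Warnaar and Zudilin \cite{WZ}.
A relation between the same $q$-series and the W-algebras in the first row of Table \ref{tab} was proposed on physical grounds in \cite{CGK}.
In types $D$ and $E$ the modularity of $\chi_k(1;q)$, which follows from (3), is part of a folklore conjecture on Nahm sums; see \cite{SW}.
Level one is treated by character identities in \cite{NS1}.
The sequel \cite{NS2} conjectures formulae at higher level and raises the problem of extending Stoyanovsky's flat family to these types.
We know of no earlier deformation of a principal subspace of type $D$ or $E$ to a rational algebra, at any level.
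We do not compare our characters with the explicit formulae of \cite{NS2}, and we do not treat non-simply-laced $\fg$.

The proof uses no $q$-series identity, and has two steps.
The centralizer $\fa=\fs^f$ is a deformation of $\fn$ inside $\fg$, and Stoyanovsky's argument shows that the currents of $\fa$ generate a flat deformation of $P_k(\fg)$.
This algebra is not simple, so we deform a second time, from the currents of $\fa$ to the generators of $\W_k$.
The second step is possible because $\W_0=\C$: translation of W-algebras, due to Bershtein--Feigin--Litvinov \cite{BFL} for $\fsl_2$ and to Arakawa--Creutzig--Feigin \cite{ACF} in general, then maps $\W_k$ into $\W_0\otimes L_k(\fs)=L_k(\fs)$.
A similar link between minimal W-algebras and currents of a centralizer was observed at level one by Kawasetsu \cite{Kaw}.

\section{Deformations of nilpotent Lie algebras}\label{sec:lie}

From now on $\fg$ is as in Table \ref{tab}.
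Fix a triangular decomposition $\fg=\fn\oplus\ft\oplus\fn^-$ and put $\fb^-=\ft\oplus\fn^-$.
We denote root vectors by $e_\alpha$ and write $e_i=e_{\alpha_i}$.
The invariant form $(\cdot|\cdot)$ gives roots squared length $2$; it restricts to the normalized form of $\fs$.
The grading of $\fg$ by height is defined by the coweight $\rho^\vee$.

\subsection{The centralizer $\fa$}

Let $\fa=\fs^f$, and let $H$ be the connected group of automorphisms of $\fg$ with Lie algebra $\fa$.
The following lemma is proved in Appendix \ref{app}.
It says that $\fa$ is one of the model subalgebras studied in \cite{GZ,AHV,Luna}.

\begin{lem}\label{lem:position}
The Lie algebra $\fa$ is perfect and has a simple Levi factor.
After conjugating the pair $(\fs,f)$ in $\fg$, we have
\[
	\fg=\fa\oplus\fb^-\,,\qquad \zeta\in\fs\,,\qquad [\zeta,f]=f\,.
\]
\end{lem}

We fix such a position.
By the graded Jacobson--Morozov theorem, $f$ belongs to an $\fsl_2$-triple in $\fs$ whose neutral element $2x$ commutes with $\zeta$; here $[x,f]=-f$.
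Write $\fs_p$ and $\fa_p$ for the eigenspaces of $\ad x$.
Then $\fa_0$ is a Levi factor of $\fa$, the nilradical is $\bigoplus_{p>0}\fa_{-p}$, and
\begin{equation}\label{eq:y}
	y:=\zeta+x
\end{equation}
is a semisimple element of $\fa_0$.

For a positive root $\alpha$, let $\te_\alpha$ be the unique element of $\fa$ in $e_\alpha+\fb^-$.
These elements form a basis of $\fa$, and $[\zeta,\te_\alpha]=\alpha(\zeta)\te_\alpha$ because $\zeta$ normalizes both $\fa$ and $\fb^-$.
The component of greatest height of $\te_\alpha$ is $e_\alpha$, so $\epsilon^{-\rho^\vee}\fa$ tends to $\fn$ as $\epsilon\to0$.
We write $\te_i=\te_{\alpha_i}$.

\begin{eg}
For $\fg=\fsl_4$ let $\fs$ preserve the form $v_1^*\wedge v_2^*+v_3^*\wedge v_4^*$.
In terms of matrix units, $f=E_{12}-E_{14}-E_{32}+E_{34}$ and $\zeta=\frac12\operatorname{diag}(1,-1,1,-1)$, and
\[
	\te_1=E_{12}\,,\qquad \te_2=E_{23}+E_{21}+E_{43}+E_{41}\,,\qquad \te_3=E_{34}\,.
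\]
These three matrices of rank one generate the semidirect product of $\fsl_2$ with the three-dimensional Heisenberg algebra.
\end{eg}

\subsection{Generators and relations}

Presentations like the one in the next proof were studied in \cite{DP}.

\begin{lem}\label{lem:E}
There is an $\fsl_2$-triple $(E,\eta,E')$ in $\fa_0$ with the following properties.
\begin{enumerate}
\item Every $\te_i$ is conjugate to $E$ under $H$, and $E$ generates $\fa$ as an ideal.
\item The triple is conjugate in $\fg$ to the triple of a root. In particular $(\eta|\eta)=2$.
\item $\tr_{\fa}(\ad\eta)^2=2h+2$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $i\neq j$ and let $\fp\supset\fb^-$ be the parabolic subalgebra whose Levi factor has simple roots $\alpha_i,\alpha_j$.
The subalgebra $\fa\cap\fp$ has as a basis the $\te_\alpha$ with $\alpha$ a positive root of this Levi factor.

If $i$ and $j$ are not adjacent, $\zeta$ has odd eigenvalues on $\fa\cap\fp$ and an even eigenvalue on $[\te_i,\te_j]$. Hence
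\begin{equation}\label{eq:rel1}
	[\te_i,\te_j]=0\,.
\end{equation}
If they are adjacent, $u=[\te_i,\te_j]$ has top component $[e_i,e_j]\neq0$.
So $\te_i,u,\te_j$ is a basis of $\fa\cap\fp$, with distinct $\zeta$-eigenvalues $\varepsilon_i,0,-\varepsilon_i$.
Together with $[u,u]=0$ this gives a constant $c_{ij}$ such that
\begin{equation}\label{eq:rel2}
	[[\te_i,\te_j],\te_i]=c_{ij}\,\te_i\,,\qquad [[\te_i,\te_j],\te_j]=-c_{ij}\,\te_j\,.
\end{equation}
The $\te_i$ generate $\fa$, since their top components generate $\fn$.
The abstract Lie algebra defined by \eqref{eq:rel1} and \eqref{eq:rel2} has dimension at most $\dim\fn$, since its associated graded algebra satisfies the Serre relations.
So these relations present $\fa$.

We claim that $c_{ij}\neq0$ for every edge.
First, every proper ideal of $\fa$ lies in the nilradical.
Indeed, any other ideal maps onto the simple quotient $\fa_0$, so the quotient of $\fa$ by it is both nilpotent and perfect.
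Now suppose $c_{ij}=0$.
Removing the edge splits the Dynkin diagram into two parts.
Sending the generators of one part to zero and fixing the others respects the relations, and defines a nonzero endomorphism of $\fa$.
Thus the generators of each part lie in a proper ideal.
Then all the $\te_i$ lie in the nilradical, which is absurd.

It follows that $\fa\cap\fp\cong\fsl_2$ for every edge, with $\te_i$ and $\te_j$ nilpotent in it.
Hence $\te_i$ and $\te_j$ are conjugate under $H$, and so are all the generators, since the diagram is connected.
Fix one edge.
By Malcev's theorem, $\fa\cap\fp$ is conjugate under $H$ to a subalgebra of $\fa_0$.
Let $(E,\eta,E')$ be a standard basis of this subalgebra.
Then (1) holds.

By Malcev's theorem again, $\fa\cap\fp$ is conjugate within $\fp$ to its projection to the derived Levi factor $\fsl_3$.
The projection of $\te_i$ lies in the $\zeta$-eigenspace $\C e_{\alpha_i}\oplus\C e_{-\alpha_j}$ of $\fsl_3$, whose nonzero elements have rank one.
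So $\fa\cap\fp$ is conjugate within $\fp$ to a root subalgebra of $\fsl_3$, which gives (2).

Finally, $\fa/(\fa\cap\fp)\cong\fg/\fp$ as modules over $\fa\cap\fp$.
The square of a coroot of $\fsl_3$ has trace $4h$ on $\fg$ and $12$ on $\fsl_3$, hence trace $\frac12(4h-12)$ on $\fg/\fp$.
Adding the trace $8$ on $\fsl_2$ gives (3).
\end{proof}

\subsection{Affinization}

For a subalgebra $\mathfrak c\subset\fg$, let $V^k(\mathfrak c)$ be its universal affine vertex algebra with respect to $k(\cdot|\cdot)$.
Let $L_k(\fa)$ be the image of $V^k(\fa)$ in $L_k(\fg)$.
We identify $a\in\fg$ with $a_{-1}\vac$.

Let $\gamma\in\fg$ be semisimple with rational eigenvalues, and let $Y$ be a subspace of $V^k(\fg)$ or $L_k(\fg)$.
We denote by $\ini_\gamma Y$ the span of the components of greatest $\gamma_0$-eigenvalue of the vectors of $Y$.
Suppose that $Y$ is graded by operators that commute with $\gamma_0$ and have finite-dimensional joint eigenspaces.
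Then $\ini_\gamma Y=\lim_{\epsilon\to0}\epsilon^{-\gamma}Y$, and this space has the same graded dimension as $Y$.
If $Y$ is a vertex subalgebra with an ideal $I$, then $\ini_\gamma Y$ is a vertex subalgebra with ideal $\ini_\gamma I$.

A vector of weight $\mu$ in $L_k(\fg)$ has $L_0$-eigenvalue at least $(\mu|\mu)/2k$.
So on $L_k(\fg)$ every operator $L_0+\gamma_0$ is bounded below and has finite-dimensional eigenspaces.

We use the following presentation, proved in \cite[Appendix B]{CG} for type $A$ and in \cite[Theorem 4.1]{BK} for types $D$ and $E$.

\begin{thm}\label{thm:pres}
The kernel of $V^k(\fn)\to P_k(\fg)$ is the ideal generated by the vectors $(e_i)_{-1}^{k+1}\vac$.
\end{thm}

The next argument is Stoyanovsky's.

\begin{prop}\label{prop:affine}
Let $k\geq1$. The kernel of $V^k(\fa)\to L_k(\fa)$ is the ideal generated by $E_{-1}^{k+1}\vac$, and $\ini_{\rho^\vee}L_k(\fa)=P_k(\fg)$.
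In particular, $\tr_{L_k(\fa)}q^{L_0}z^{\zeta_0}=\chi_k(z;q)$.
\end{prop}

\begin{proof}
Let $I$ be the ideal generated by $E_{-1}^{k+1}\vac$.
It lies in the kernel by Lemma \ref{lem:E}(2).
It is stable under $H$, so it contains every $(\te_i)_{-1}^{k+1}\vac$ by Lemma \ref{lem:E}(1).

The algebra $\ini_{\rho^\vee}V^k(\fa)$ contains $V^k(\fn)$, and equals it by comparison of characters.
Its ideal $\ini_{\rho^\vee}I$ contains every $(e_i)_{-1}^{k+1}\vac$.
Also, $\ini_{\rho^\vee}L_k(\fa)$ contains $\fn$, hence $P_k(\fg)$.
By Theorem \ref{thm:pres}, the $L_0$-characters therefore satisfy
\[
	\ch P_k(\fg)\leq\ch L_k(\fa)\leq\ch V^k(\fa)/I\leq\ch P_k(\fg)
\]
coefficientwise, and equality holds throughout.
The last claim follows because $L_k(\fa)$ is graded by $L_0$ and $\zeta_0$.
\end{proof}

\section{Drinfeld--Sokolov reduction of deformations}\label{sec:DS}

\subsection{W-algebra preliminaries}

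Let $V$ be a vertex algebra with a homomorphism $V^\ell(\fs)\to V$.
Its BRST complex is $\CC(V)=V\otimes\mathcal F$.
The algebra $\mathcal F$ is generated by odd ghosts $\varphi_\alpha,\varphi^\alpha$, indexed by a homogeneous basis $u_\alpha$ of $\fs_{>0}$, and by even neutral fields $\Phi_\alpha$, indexed by the basis of $\fs_{1/2}$.
The differential $d$ is the zero mode of $\sum_\alpha u_\alpha\varphi^\alpha+Q'$, where $Q'\in\mathcal F$ does not depend on $V$.
We denote the cohomology by $H_f(V)$.

The complex is graded by \emph{weight}.
This is $L_0-x_0$ on $V$, and for $u_\alpha\in\fs_p$ the fields $\varphi^\alpha,\varphi_\alpha,\Phi_\alpha$ have weights $p,1-p,\frac12$.
The differential preserves the weight and commutes with the natural action of $\fa_0$.

For $b\in\fs$, let $J^b$ be the usual sum of the current $b$ and a bilinear expression in the ghosts.
Let $\CC^-\subset\CC(V^\ell(\fs))$ be the subalgebra generated by the $J^b$ with $b\in\fs_{\leq0}$, the $\varphi^\alpha$ and the $\Phi_\alpha$.
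These generators have positive weight.
We use the following facts; (W1)--(W3) are from \cite{KRW} and \cite[Theorems 2.1 and 4.1]{KW04}, and (W4) is from \cite{Ara}.

\begin{enumerate}
\item[(W1)] $\CC^-$ is a subcomplex, freely generated by these fields.
Its cohomology is concentrated in ghost degree zero and equals the universal W-algebra $\W^\ell=H_f(V^\ell(\fs))$.
The $J^b$ with $b\in\fs_{\leq0}$ commute with the $\Phi_\alpha$ and generate an affine vertex algebra of $\fs_{\leq0}$ whose level form is supported on $\fs_0$.
The whole complex is generated by $\CC^-$, the $\varphi_\alpha$ and the $d\varphi_\alpha$.

\item[(W2)] $\W^\ell\subset\CC^-$ is freely generated by fields $W^a$, of weight $1+p$ for $a\in\fa_{-p}$.
The difference $W^a-J^a$ is a normally ordered differential polynomial in the $\Phi_\alpha$ and the $J^b$ with $b\in\fs_{-p'}$, $0\leq p'<p$.
We choose $a\mapsto W^a$ linear and $\fa_0$-equivariant.

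\item[(W3)] For $a\in\fa_0$, the zero mode of $W^a$ is the natural action of $a$.
These fields generate an affine vertex algebra of $\fa_0$ with level form
\[
	(\ell+h^\vee_\fs)(a|b)-\tfrac12\tr_{\fs_0\oplus\fs_{1/2}}(\ad a\,\ad b)\,.
\]

\item[(W4)] For every integer $k\geq0$, the level $\ell_k$ is admissible for $\fs$, and the associated variety of $L_{\ell_k}(\fs)$ is the closure of the orbit of $f$.
The cohomology $H_f(L_{\ell_k}(\fs))$ is concentrated in degree zero, and it is a nonzero lisse quotient of $\W^{\ell_k}$.
\end{enumerate}

In the proofs we \emph{define} $\W_k=H_f(L_{\ell_k}(\fs))$ for $k\geq0$.
Its simplicity is shown in Proposition \ref{prop:embed}.

\subsection{An upper bound}

Grade the part of $\CC^-$ of ghost degree zero by \emph{depth}: give $J^b$ depth $p$ for $b\in\fs_{-p}$, and give $\Phi_\alpha$ depth $0$.
By (W1) this is a grading of vertex algebras.
Let $F_p\W^\ell$ be the space of elements whose components have depth at most $p$.
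Quotients of $\W^\ell$ receive the quotient filtration.

\begin{lem}\label{lem:gr}
For $k\geq0$ we have $\gr\W^{\ell_k}\cong V^k(\fa)$, with the symbol of $W^a$ corresponding to $a$.
The space $F_p$ is spanned by the ordered monomials in the $W^a$ and their derivatives of total depth at most $p$.
\end{lem}

\begin{proof}
Let $a\in\fa_{-p}$.
A monomial of weight $1+p$ containing $s\geq1$ currents has depth at most $1+p-s$.
By (W2), the deepest component of $W^a$ is therefore $J^a$ if $p>0$, and $W^a$ itself if $p=0$.
These components satisfy the operator products of an affine vertex algebra of $\fa$, whose level form is supported on $\fa_0$ and given by (W3).
Ordered monomials in them are linearly independent, because their terms with the most currents are ordered monomials in the $J^a$.
Since ordered monomials in the $W^a$ span $\W^{\ell_k}$, it remains only to compute the level.

By $\fsl_2$-theory, $\fs_0\oplus\fs_{1/2}\cong\fa$ as $\fa_0$-modules.
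By \eqref{eq:level} and Lemma \ref{lem:E}, the level form takes the value $(2k+h+1)-(h+1)=k(\eta|\eta)$ on $(\eta,\eta)$.
As $\fa_0$ is simple, the form equals $k(\cdot|\cdot)$ on $\fa_0$.
The restriction of $(\cdot|\cdot)$ to $\fa\subset\fs_{\leq0}$ is also supported on $\fa_0$.
\end{proof}

The last assertion of the next lemma is an instance of a collapsing level, cf.\ \cite{AvEM}.

\begin{lem}\label{lem:null}
For $k\geq0$ we have $(W^E_{-1})^{k+1}\vac=0$ in $\W_k$. Moreover, $\W_0=\C$.
\end{lem}

\begin{proof}
Choose a basis of $\fa$ consisting of joint eigenvectors of $x$ and $\eta$.
By Lemma \ref{lem:E}(2), the $\eta$-eigenvalues are at most $2$.
The graded algebra of Li's filtration \cite{Li05} on $\W_k$ is commutative and is generated by the images of the $\partial^nW^a$.
The images of the $W^a$ are nilpotent because $\W_k$ is lisse, and hence so are their derivatives.
So there is a constant $c$ such that a nonzero monomial has at most $c$ factors $W^a$ or $\partial W^a$.
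Its other factors have weight at least $3$.
Consequently the $\eta$-eigenvalues in weight $n$ are at most $2c+2n/3$.

The vector $(W^E_{-1})^n\vac$ has weight $n$ and $\eta$-eigenvalue $2n$, so it vanishes for large $n$.
The identity
\[
	W^{E'}_1(W^E_{-1})^n\vac=n(k+1-n)(W^E_{-1})^{n-1}\vac
\]
then shows that it vanishes for $n=k+1$.

For $k=0$, it follows that $\gr\W_0$ is a quotient of $V^0(\fa)$ in which $E$ vanishes.
By Lemma \ref{lem:E}(1), all of $\fa$ vanishes in it.
As $\W_0\neq0$, we get $\W_0=\C$.
\end{proof}

\subsection{Translation}\label{sec:transl}

Fix $k\geq1$ and put $L=L_k(\fs)$.
By integrability, this is the subalgebra of $L_k(\fg)$ generated by $\fs$.
Let $L[p]$ be the eigenspaces of $x_0$ on $L$.
The BRST complex for the diagonal action on $V^{\ell_0}(\fs)\otimes L$ is
\[
	\mathcal K=\CC(V^{\ell_0}(\fs))\otimes L\,,\qquad d=d_1+d_2\,.
\]
Here $d_1$ is the differential of the first factor and $d_2$ is the zero mode of $\sum_\alpha\varphi^\alpha\otimes u_\alpha$.
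Call the elements of $\CC(V^{\ell_0}(\fs))\otimes L[p]$ homogeneous of \emph{order} $p$, and let $G^p$ be the sum of the components of order at least $p$.
The operator $d_1$ preserves the order, and $d_2$ raises it.

That $d$ and $d_1$ have isomorphic cohomology is the theorem of \cite{ACF}.
We need to control leading terms, so we give a proof.

\begin{lem}\label{lem:psi}
There is an automorphism $\psi$ of the vertex superalgebra $\mathcal K$ such that
\[
	\psi d=d_1\psi\,,\qquad(\psi-1)G^p\subset G^{p+1/2}\,.
\]
It preserves weight and ghost degree, commutes with $\fa_0$, and maps $\CC(I)\otimes L$ onto itself for every ideal $I$ of $V^{\ell_0}(\fs)$.
\end{lem}

\begin{proof}
The subalgebra $\CC^-\otimes L$ is stable under $d_1$ and $d_2$, and its weight spaces are finite-dimensional.
We first construct an $\fa_0$-invariant $d$-cocycle
\[
	\tilde x\in\vac\otimes x+G^{1/2}
\]
in $\CC^-\otimes L$, of weight $1$ and ghost degree $0$.
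Start from $c=\vac\otimes x$, for which $dc\in G^{1/2}$.
If $dc\in G^p$, its component of order $p$ is a $d_1$-cocycle of ghost degree $1$.
By (W1) it equals $d_1c'$ for some $c'$ of order $p$, which can be chosen invariant since $\fa_0$ is simple.
Then $d(c-c')\in G^{p+1/2}$.
The process ends by finite-dimensionality.

The zero mode $\delta=\tilde x_{(0)}$ is an even derivation of $\mathcal K$.
It preserves weight and ghost degree, and commutes with $d$ and $\fa_0$.
It preserves each $G^p$ and acts on $G^p/G^{p+1/2}$ by the scalar $p$.

We claim that $\delta$ is locally finite.
The span of $\vac$ and the $\varphi_\alpha$ is stable under the non-negative modes of the generators of $\CC^-$.
So the $\CC^-$-module $Y$ that it generates has weights bounded below and finite-dimensional weight spaces.
The same holds for $Y\otimes L$, which is stable under $\delta$.
The vectors on which $\delta$ is locally finite form a $d$-stable subalgebra.
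It contains $\CC^-\otimes L$ and the $\varphi_\alpha$, hence also $d_1\varphi_\alpha=d\varphi_\alpha-d_2\varphi_\alpha$, as $d_2\varphi_\alpha\in\vac\otimes L$.
By (W1) it is all of $\mathcal K$.

On a finite-dimensional $\delta$-stable subspace the filtration $G^\bullet$ is finite, and $\delta$ acts on the graded pieces by distinct scalars.
Hence $\delta$ is diagonalizable, its $p$-eigenspace lies in $G^p$, and taking the component of order $p$ maps this eigenspace bijectively onto the elements of order $p$.
Let $\psi$ be the direct sum of these bijections.
It is multiplicative because $\delta$ is a derivation, and $\psi d=d_1\psi$ because $d$ preserves the eigenspaces.
The same argument applies to $\CC(I)\otimes L$, which is $\delta$-stable and graded by order.
The remaining properties hold by construction.
\end{proof}

\begin{prop}\label{prop:embed}
The vertex algebra $\W_k$ is simple.
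There is an $\fa_0$-equivariant embedding $\phi:\W_k\to L$ that takes $L_0^W$ to $L_0-x_0$ and satisfies
\begin{equation}\label{eq:lead}
	\phi(W^a)\in a+\bigoplus_{p'>-p}L[p']\qquad\text{for }a\in\fa_{-p}\,.
\end{equation}
\end{prop}

\begin{proof}
Put $B=L_{\ell_0}(\fs)\otimes L$.
By Lemmas \ref{lem:psi} and \ref{lem:null}, $\psi$ induces an isomorphism
\[
	H_f(B)\cong\W_0\otimes L=L\,.
\]
The diagonal currents generate a subalgebra $A\subset B$ isomorphic to $L_{\ell_k}(\fs)$, by Kac and Wakimoto \cite{KW88,KW90}.
Indeed, the character of $B$ times the Weyl denominator is anti-invariant under the integral Weyl group.
So all composition factors of $B$ are admissible, while no composition factor of the maximal ideal of $V^{\ell_k}(\fs)$ is.
Let $\phi$ be the induced map $\W_k=H_f(A)\to H_f(B)\cong L$.
It preserves weights and commutes with $\fa_0$.

The contravariant form of $B$ is nondegenerate on the irreducible submodule $A$, so $B=A\oplus A^\perp$.
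The complement is an $A$-module.
It is stable under the translation operator $\partial=L_{-1}$, because $A$ is stable under $L_1$.
Hence $\phi$ is injective, and there is a projection $\pi:L\to\W_k$ of $\W_k$-modules that commutes with $\partial$.

Let $I\neq0$ be an ideal of $\W_k$.
Since $L$ is simple, $\vac$ is a sum of vectors $u_{(n)}w$ with $u\in L$ and $w\in I$.
By skew-symmetry, it is then a sum of vectors $\partial^m(w_{(n)}u)$.
Applying $\pi$ gives $\vac\in I$.
So $\W_k$ is simple.

It remains to prove \eqref{eq:lead}.
The image of $W^a$ in $\mathcal K$ is obtained by substituting $J^b\otimes\vac+\vac\otimes b$ for each $J^b$.
It has weight $1+p$.
A term with $s\geq1$ currents in the factor $L$ has order at least $s-1-p$, with equality only if it has no derivatives and no other factors.
So the only such term of order at most $-p$ is $\vac\otimes a$.
The terms with $s=0$ have order $0$.
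If $p>0$ they lie in $G^{-p+1/2}$.
If $p=0$ they add up to $W^a\otimes\vac$, and $W^a$ vanishes in $\W_0=\C$.
Applying $\psi$ changes the image only by an element of $G^{-p+1/2}$, and passing to $d_1$-cohomology respects the order.
This gives \eqref{eq:lead}.
\end{proof}

\section{Character formulae}

\subsection{The main theorem}

We regard $\phi$ as a map to $L_k(\fg)$.
By \eqref{eq:y}, it takes the grading operator $L_0^W+y_0$ to $L_0+\zeta_0$.

\begin{thm}\label{thm:main}
Let $k\geq1$. Then $\gr\W_k\cong L_k(\fa)$.
For every sufficiently large integer $N$, the coweight $\gamma=N\zeta+\rho^\vee$ satisfies
\[
	\ini_\gamma\phi(\W_k)=P_k(\fg)\,.
\]
\end{thm}

\begin{proof}
By \eqref{eq:lead} and Lemma \ref{lem:gr}, $\phi$ maps $F_p\W_k$ into $\bigoplus_{p'\geq-p}L[p']$.
Passing to graded algebras gives homomorphisms
\begin{equation}\label{eq:chain}
	V^k(\fa)\twoheadrightarrow\gr\W_k\longrightarrow L_k(\fg)\,,
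\end{equation}
whose composite is the natural map onto $L_k(\fa)$.
The first map kills $E_{-1}^{k+1}\vac$ by Lemma \ref{lem:null}.
By Proposition \ref{prop:affine}, this vector generates the kernel of the composite.
So the second map is an isomorphism onto $L_k(\fa)$.
It respects weights and the action of $\fa_0$, and therefore
\begin{equation}\label{eq:vac}
	\tr_{\W_k}q^{L_0^W+y_0}=\tr_{L_k(\fa)}q^{L_0+\zeta_0}=\tr_{P_k(\fg)}q^{L_0+\zeta_0}=\chi_k(q;q)\,.
\end{equation}

Now write $\te_i=\sum_pa_p$ with $a_p\in\fa_{-p}$.
Each $a_p$ has $\zeta$-eigenvalue $\varepsilon_i$, since $\zeta$ commutes with $x$.
The vector $\phi(W^{a_p})-a_p$ has the same $y$-eigenvalue as $a_p$, and its components have larger $x$-eigenvalues.
As $\zeta=y-x$, they have smaller $\zeta$-eigenvalues.
Thus
\[
	\phi(W^{\te_i})=e_i+\bigl(\text{terms of $\zeta$-eigenvalue $\varepsilon_i$ and height}\leq0\bigr)+\bigl(\text{terms of $\zeta$-eigenvalue}<\varepsilon_i\bigr)\,.
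\]
These are finitely many finite sums.
So for large $N$, the component of $\phi(W^{\te_i})$ of greatest $\gamma$-eigenvalue is $e_i$ for every $i$.
The subalgebra $\ini_\gamma\phi(\W_k)$ then contains $P_k(\fg)$.
By \eqref{eq:vac}, the two have the same graded dimension with respect to $L_0+\zeta_0$, so they are equal.
\end{proof}

The flat family of Theorem \ref{thm:intro} is the Rees algebra of the filtration of $\phi(\W_k)$ by $\gamma$-eigenvalue.
It is free of finite rank over $\C[\epsilon]$ in each degree.

\begin{cor}\label{cor:W}
The maximal ideal of $\W^{\ell_k}$ is generated by $(W^E_{-1})^{k+1}\vac$, and the character of $\W_k$ satisfies \eqref{eq:vac}.
Replacing each field $e_i(z)$ by $W^{\te_i}(z)$, and its powers by normally ordered powers, turns the quasi-particle basis \cite{Geo,BK} of $P_k(\fg)$ into a basis of $\W_k$.
\end{cor}

\begin{proof}
Let $\mathcal Q$ be the quotient of $\W^{\ell_k}$ by the ideal generated by this vector.
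It maps onto $\W_k$, and $\gr\mathcal Q$ is a quotient of $L_k(\fa)\cong\gr\W_k$ by Proposition \ref{prop:affine}.
So $\mathcal Q=\W_k$, which is simple.
The lifted monomials are homogeneous for $L_0^W+y_0$, and their components of greatest $\gamma$-eigenvalue form a basis of $P_k(\fg)$.
So they are linearly independent, and they span by \eqref{eq:vac}.
\end{proof}

\begin{rmk}\label{rmk:A1}
For $\fg=\fs=\fsl_2$, take $f=e_1$ and $\ell_k=k-\frac12$, so that $\zeta=-x$.
Then $\W_k$ is the Virasoro minimal model $(2,2k+3)$ and $\W_0=\C$.
Section \ref{sec:transl} applies unchanged and gives $\ini_\zeta\phi(\W_k)\supset P_k(\fsl_2)$.
The two characters agree by the Andrews--Gordon identity, so Theorem \ref{thm:intro} holds here as well.
For $k=1$ this embedding is found in \cite{BFL}.
\end{rmk}

\subsection{The Nahm sum}

The grading of $P_k(\fg)$ by $L_0$ alone does not deform to the vacuum module of $\W_k$.
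We recover it on a twisted module.
A $\W_k$-module is called \emph{Ramond twisted} if it is twisted by the involution $e^{2\pi iL_0^W}$.

\begin{thm}\label{thm:ramond}
There is an irreducible Ramond twisted $\W_k$-module $M$, with lowest conformal weight $h_M$, such that
\[
	\tr_Mq^{L_0^W-h_M}=\chi_k(1;q)\,.
\]
\end{thm}

\begin{proof}
Let
\[
	\Delta(z)=z^{x_0}\exp\Bigl(\sum_{n\geq1}\frac{x_n}{-n}(-z)^{-n}\Bigr)\,.
\]
By \cite{Li96}, the fields $Y(\Delta(z)u,z)$ make $L$ into a twisted module over itself, with respect to the involution $e^{2\pi ix_0}$.
Through $\phi$ it becomes a Ramond twisted $\W_k$-module.
Expand the field of a vector $w\in\W_k$ of weight $m$ as $\sum_{n\in\Z}w_nz^{-n-m}$.
Since $\phi(w)$ has eigenvalue $m$ under $L_0-x_0$, the operator $w_n$ lowers the original grading $L_0$ of $L$ by $n$.

Let $M$ be the submodule generated by $\vac$.
Its part of degree zero is $\C\vac$, so $L_0^W=L_0+h_M$ on $M$ for a constant $h_M$.
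By Proposition \ref{prop:affine}, the character formula amounts to $\ch M=\ch L_k(\fa)$.

Let $a\in\fa_{-p}$.
We have $(x|a)=0$, because $x\in[\fs,f]$.
So by \eqref{eq:lead}, $W^a_n$ is the sum of the untwisted mode $a_n$ and operators that change the $x_0$-eigenvalue by more than $-p$.
Hence $\ini_{-x}M$ is stable under all the $a_n$ and contains $L_k(\fa)$.
This gives $\ch M\geq\ch L_k(\fa)$.

For the reverse inequality, let $F_pM$ be the span of the vectors $w^1_{n_1}\cdots w^s_{n_s}\vac$ with $w^i\in F_{p_i}\W_k$ and $\sum p_i\leq p$.
Then $\gr M$ is a twisted module over $\gr\W_k$, generated by the image of $\vac$.
By Lemma \ref{lem:gr} and the commutator formula, the symbols of the $W^a_n$ satisfy
\[
	[W^a_m,W^b_n]=W^{[a,b]}_{m+n}+mk\,(a|b)\,\delta_{m+n,0}\,.
\]
The generating vector is killed by the modes with $n>0$.
The zero modes act on it by a character of $\fa$, which vanishes because $\fa$ is perfect.
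So $\gr M$ is a quotient of the vacuum module $V^k(\fa)$.
By Lemma \ref{lem:null}, $W^E(z)^{k+1}=0$ on $M$, so the kernel contains the coefficients of $E(z)^{k+1}\vac$.
The submodule that these generate is the ideal generated by $E_{-1}^{k+1}\vac$.
Proposition \ref{prop:affine} now gives $\ch M\leq\ch L_k(\fa)$.

Finally, $L_0+\zeta_0$ has integer eigenvalues, so the Ramond involution of $\W_k$ is the inner automorphism $e^{2\pi iy_0}$.
Twisting by the operator $\Delta(z)$ of the current $W^y$ therefore turns $M$ into an untwisted module with the same submodules.
On $M$ we have $W^y_0=y_0$, since both operators kill $\vac$ and have the same commutators with the modes.
So the untwisted module is graded by $L_0+y_0$, up to a constant, and this grading is bounded below with finite-dimensional pieces.
As $\W_k$ is rational \cite{McR}, $M$ is completely reducible.
It is generated by its one-dimensional lowest weight space, so it is irreducible.
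\end{proof}

The Ramond twisted Zhu algebra of the lisse algebra $\W_k$ is semisimple \cite{AvE}.
By \cite{vE}, the normalized characters of its irreducible Ramond twisted modules then span a finite-dimensional representation of $\mathrm{SL}_2(\Z)$.
Theorem \ref{thm:ramond} thus has the following consequence.

\begin{cor}
Let $c$ be the central charge of $\W_k$ and put $q=e^{2\pi i\tau}$.
Then $q^{h_M-c/24}\chi_k(1;q)$ is a component of a vector-valued modular function for $\mathrm{SL}_2(\Z)$.
\end{cor}

\appendix

\section{Some background on nilpotent orbits}\label{app}

We prove Lemma \ref{lem:position}.
Let $\OO\subset\fs$ be the orbit in Table \ref{tab}.
The standard tables \cite{Car,CM} give the Levi factors $\fa_0$ listed there, and they give $\dim\fa=\dim\fn$.
In the order of the rows, this dimension is
\[
	n(2n-1)\,,\quad 2n(2n-1)\,,\quad 2n(2n+1)\,,\quad 36\,,\quad 63\,,\quad 120\,.
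\]
All six orbits are rigid \cite{CM}.
The centralizer of a rigid nilpotent element is perfect, except for six orbits in the exceptional types \cite{Yak,dG,PT}.
These are $\tilde A_1$ in $G_2$, $\tilde A_2+A_1$ in $F_4$, $(A_3+A_1)'$ in $E_7$, and $A_3+A_1$, $A_5+A_1$, $D_5(a_1)+A_2$ in $E_8$.
None of them occurs in Table \ref{tab}, so $\fa$ is perfect.

\subsection{An open orbit}

If $\fs=\fg$, put $\fm=\fg$.
Otherwise $(\fg,\fs)$ is a symmetric pair, and we let $\fm$ be the semisimple subalgebra generated by the black nodes of its Satake diagram.
These are the odd nodes of $A_{2n-1}$, the subdiagram $D_{2n}$ of $D_{2n+1}$, and the subdiagram $D_4$ of $E_6$.
By the Iwasawa decomposition, we can position $\fs$ so that $\fm\subset\fs$ and
\[
	\fs+\fb^-=\fg\,,\qquad \fs\cap\fb^-=\fb_\fm:=\fm\cap\fb^-\,.
\]
Inside $\fs$, the algebra $\fm$ is spanned by a Cartan subalgebra and the long root spaces.
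Let $B_\fm$ be the Borel subgroup with Lie algebra $\fb_\fm$.
From $\dim\fa=\dim\fn$ we get $\dim\OO=\dim\fb_\fm$.

We claim that $B_\fm$ has an open orbit in $\OO$.
By Panyushev's theorem \cite{Pan94}, a nilpotent orbit has an open Borel orbit if and only if its elements satisfy $(\ad u)^4=0$.
When $\fs=\fg$ this condition holds for $\OO$, which proves the claim.

In the other cases let $\operatorname{pr}:\fs\to\fm$ be the orthogonal projection; compare \cite{BrK}.
Its kernel is the sum of the short root spaces.
The cone $\overline\OO$ contains no short root vector.
By Borel's fixed point theorem it therefore meets the kernel only in $0$, so $\operatorname{pr}$ is finite on $\overline\OO$.
Since $\operatorname{pr}|_\OO$ is the moment map for $\fm$, the group of $\fm$ has an open orbit in $\OO$.
So the cone $\operatorname{pr}(\overline\OO)$ is the closure of a nilpotent orbit $\OO'\subset\fm$ of dimension $\dim\fb_\fm$.
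It suffices to check Panyushev's condition for $\OO'$.
\begin{itemize}
\item For $\fm=nA_1$ it is automatic.
\item For $\fm=D_4\subset F_4$, the only orbit of dimension $16$ is $(3,2,2,1)$, which satisfies it.
\item For $\fm=D_{2n}\subset B_{2n}$, an element of $\OO$ is a matrix $\bigl(\begin{smallmatrix}u&v\\-v^t&0\end{smallmatrix}\bigr)$ of square zero.
Then $u^2=vv^t$ has rank at most one.
So $u$ has at most one Jordan block of size $3$ and none larger, and $(\ad u)^4=0$.
\end{itemize}

Now choose $f$ in the open $B_\fm$-orbit.
Its stabilizer in $\fb_\fm$ is zero, so $\fa\cap\fb^-=0$ and $\fg=\fa\oplus\fb^-$.

\subsection{The coweight $\zeta$}

The map $\fb_\fm\to[\fs,f]$, $u\mapsto[u,f]$, is bijective.
So there is a unique $\zeta'\in\fb_\fm$ with $[\zeta',f]=f$, and the skew form $(f|[\cdot,\cdot])$ is nondegenerate on $\fb_\fm$.
In other words, the functional $(f|\cdot)$ lies in the open coadjoint orbit of $B_\fm$.

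Let $\mathcal B$ be Kostant's cascade of strongly orthogonal roots of $\fm$.
It consists of the highest roots of the simple factors, together with the cascade of the root system orthogonal to them.
In our cases $|\mathcal B|=\operatorname{rank}\fm$, and then the open coadjoint orbit contains the functional $(f_{\mathcal B}|\cdot)$, where $f_{\mathcal B}=\sum_{\beta\in\mathcal B}e_\beta$ \cite{Jos,Kos}.
After conjugating $f$ by $B_\fm$, we may assume that the two functionals agree on $\fb_\fm$.

The element $\zeta_\fm=\frac12\sum_{\beta\in\mathcal B}\beta^\vee$, studied in \cite{Pan23}, satisfies $[\zeta_\fm,f_{\mathcal B}]=f_{\mathcal B}$.
Hence
\[
	(f|[u,\zeta_\fm])=(f|u)=(f|[u,\zeta'])\qquad\text{for all }u\in\fb_\fm\,,
\]
and nondegeneracy gives $\zeta'=\zeta_\fm$.
It remains to check that $\alpha_i(\zeta_\fm)=\varepsilon_i$ for every simple root of $\fg$.
\begin{itemize}
\item For $A_{2n-1}$ we have $\zeta_\fm=\frac12(\alpha_1^\vee+\alpha_3^\vee+\dots+\alpha_{2n-1}^\vee)$, and the claim is clear.
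\item For $D_{2n}$, in orthonormal coordinates, the cascade is $\{v_{2i-1}\pm v_{2i}\}$.
So $\zeta_{D_{2n}}=v_1+v_3+\dots+v_{2n-1}$, which takes the values $\varepsilon_i$.
\item For $D_{2n+1}$ and $E_6$, each node outside $\fm$ is attached to an end node of $\fm$ whose coroot has coefficient $1$ in $\zeta_\fm$.
The value there is $-1$.
\item For $E_7$ and $E_8$ we have $\zeta_{E_7}=\frac12\theta^\vee+\zeta_{D_6}$ and $\zeta_{E_8}=\frac12\theta^\vee+\zeta_{E_7}$, where $\theta$ is the highest root.
The values on the subdiagram are unchanged.
The extra node is attached to a node whose coroot has coefficient $\frac32$ in the second summand, so the value there is $\frac12-\frac32=-1$.
\end{itemize}
Thus $\zeta'=\zeta$, and Lemma \ref{lem:position} is proved.\qed

\begin{thebibliography}{AvEM}

\bibitem[AHV]{AHV} J.~Adams, J.-S.~Huang and D.~Vogan, \emph{Functions on the model orbit in $E_8$}, Represent. Theory \textbf{2} (1998).

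\bibitem[Ara]{Ara} T.~Arakawa, \emph{Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of W-algebras}, Int. Math. Res. Not. (2015).

\bibitem[ACF]{ACF} T.~Arakawa, T.~Creutzig and B.~Feigin, \emph{Urod algebras and translation of W-algebras}, Forum Math. Sigma \textbf{10} (2022).

\bibitem[AvE]{AvE} T.~Arakawa and J.~van Ekeren, \emph{Rationality and fusion rules of exceptional W-algebras}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem[AvEM]{AvEM} T.~Arakawa, J.~van Ekeren and A.~Moreau, \emph{Singularities of nilpotent Slodowy slices and collapsing levels of W-algebras}, Forum Math. Sigma \textbf{12} (2024).

\bibitem[BFL]{BFL} M.~Bershtein, B.~Feigin and A.~Litvinov, \emph{Coupling of two conformal field theories and Nakajima--Yoshioka blow-up equations}, Lett. Math. Phys. \textbf{106} (2016).

\bibitem[BrK]{BrK} R.~Brylinski and B.~Kostant, \emph{Nilpotent orbits, normality, and Hamiltonian group actions}, J. Amer. Math. Soc. \textbf{7} (1994).

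\bibitem[BK]{BK} M.~Butorac and S.~Ko\v{z}i\'c, \emph{Principal subspaces for the affine Lie algebras in types $D$, $E$ and $F$}, J. Algebraic Combin. \textbf{56} (2022).

\bibitem[Car]{Car} R.~Carter, \emph{Finite groups of Lie type: conjugacy classes and complex characters}, Wiley, 1985.

\bibitem[CM]{CM} D.~Collingwood and W.~McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem[CG]{CG} T.~Creutzig and N.~Garner, \emph{A conjecture of Warnaar--Zudilin from deformations of Lie superalgebras}, arXiv preprint (2025).

\bibitem[CGK]{CGK} T.~Creutzig, N.~Garner and H.~Kim, \emph{Mirror symmetry and level-rank duality in 3d $\mathcal N=4$ rank 0 SCFTs}, arXiv preprint (2024).

\bibitem[dG]{dG} W.~de Graaf, \emph{Computations with nilpotent orbits in SLA}, arXiv preprint (2013).

\bibitem[DP]{DP} J.~Draisma and J.~in 't panhuis, \emph{Constructing simply laced Lie algebras from extremal elements}, Algebra Number Theory \textbf{2} (2008).

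\bibitem[vE]{vE} J.~van Ekeren, \emph{Modular invariance for twisted modules over a vertex operator superalgebra}, Comm. Math. Phys. \textbf{322} (2013).

\bibitem[FS]{FS} B.~Feigin and A.~Stoyanovsky, \emph{Functional models for representations of current algebras and semi-infinite Schubert cells}, Funct. Anal. Appl. \textbf{28} (1994).

\bibitem[GZ]{GZ} I.~Gelfand and A.~Zelevinsky, \emph{Models of representations of classical groups and their hidden symmetries}, Funct. Anal. Appl. \textbf{18} (1984).

\bibitem[Geo]{Geo} G.~Georgiev, \emph{Combinatorial constructions of modules for infinite-dimensional Lie algebras, I. Principal subspace}, J. Pure Appl. Algebra \textbf{112} (1996).

\bibitem[Jos]{Jos} A.~Joseph, \emph{A preparation theorem for the prime spectrum of a semisimple Lie algebra}, J. Algebra \textbf{48} (1977).

\bibitem[KRW]{KRW} V.~Kac, S.-S.~Roan and M.~Wakimoto, \emph{Quantum reduction for affine superalgebras}, Comm. Math. Phys. \textbf{241} (2003).

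\bibitem[KW88]{KW88} V.~Kac and M.~Wakimoto, \emph{Modular invariant representations of infinite-dimensional Lie algebras and superalgebras}, Proc. Natl. Acad. Sci. USA \textbf{85} (1988).

\bibitem[KW90]{KW90} V.~Kac and M.~Wakimoto, \emph{Branching functions for winding subalgebras and tensor products}, Acta Appl. Math. \textbf{21} (1990).

\bibitem[KW04]{KW04} V.~Kac and M.~Wakimoto, \emph{Quantum reduction and representation theory of superconformal algebras}, Adv. Math. \textbf{185} (2004); corrigendum, \textbf{193} (2005).

\bibitem[Kaw]{Kaw} K.~Kawasetsu, \emph{W-algebras with non-admissible levels and the Deligne exceptional series}, Int. Math. Res. Not. (2018).

\bibitem[Kos]{Kos} B.~Kostant, \emph{The cascade of orthogonal roots and the coadjoint structure of the nilradical of a Borel subgroup of a semisimple Lie group}, Mosc. Math. J. \textbf{12} (2012).

\bibitem[Li96]{Li96} H.~Li, \emph{Local systems of twisted vertex operators, vertex operator superalgebras and twisted modules}, Contemp. Math. \textbf{193} (1996).

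\bibitem[Li05]{Li05} H.~Li, \emph{Abelianizing vertex algebras}, Comm. Math. Phys. \textbf{259} (2005).

\bibitem[Lun]{Luna} D.~Luna, \emph{La vari\'et\'e magnifique mod\`ele}, J. Algebra \textbf{313} (2007).

\bibitem[McR]{McR} R.~McRae, \emph{On rationality for $C_2$-cofinite vertex operator algebras}, arXiv:2108.01898.

\bibitem[NS1]{NS1} \emph{Nahm sums and principal subspaces}, arXiv:2612.22160.

\bibitem[NS2]{NS2} \emph{Nahm sums and principal subspaces: parafermion twining characters}, arXiv:2612.22170.

\bibitem[Pan94]{Pan94} D.~Panyushev, \emph{Complexity and nilpotent orbits}, Manuscripta Math. \textbf{83} (1994).

\bibitem[Pan23]{Pan23} D.~Panyushev, \emph{Combinatorial and geometric constructions associated with the Kostant cascade}, J. Lie Theory \textbf{33} (2023).

\bibitem[PT]{PT} A.~Premet and L.~Topley, \emph{Derived subalgebras of centralisers and finite W-algebras}, Compos. Math. \textbf{150} (2014).

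\bibitem[Sto]{Sto} A.~Stoyanovsky, \emph{Lie algebra deformations and character formulas}, Funct. Anal. Appl. \textbf{32} (1998).

\bibitem[SW]{SW} K.~Sun and H.~Wang, \emph{Dynkin diagrams, generalized Nahm sums and 2d CFTs}, arXiv:2604.00847.

\bibitem[WZ]{WZ} S.~O.~Warnaar and W.~Zudilin, \emph{Dedekind's $\eta$-function and Rogers--Ramanujan identities}, Bull. Lond. Math. Soc. \textbf{44} (2012).

\bibitem[Yak]{Yak} O.~Yakimova, \emph{On the derived algebra of a centraliser}, Bull. Sci. Math. \textbf{134} (2010).

\end{thebibliography}

\end{document}
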